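\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem*{KHC}{K\"ahler Hodge conjecture}
\newtheorem*{GHC}{General Hodge conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\llv}{\mathfrak{llv}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\title{\textbf{The K\"ahler and general Hodge conjectures for IHSMs of generalized Kummer deformation type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

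\begin{document}
\maketitle

\begin{abstract}
For an irreducible holomorphic symplectic manifold $Y$ of generalized Kummer deformation type, projective or not, we prove that every rational Hodge class on every power of $Y$ is a linear combination of Chern classes of coherent sheaves. In particular, the Lefschetz standard conjectures hold for $Y$ in all degrees without a projectivity assumption. When $Y$ is projective, we prove Grothendieck's general Hodge conjecture for all powers of $Y$. The proofs combine Markman's hyperholomorphic sheaves and constructions of Donovan--Wang--Zhang, Floccari--Fu and Wen--Wen with a study of the Hodge group of the intermediate Jacobian of $Y$, which need not be reductive.
\end{abstract}

\section{Introduction}

\subsection{Overview}
Let $X$ be a compact K\"ahler manifold. We call a class in $H^*(X,\Q)$ \emph{analytic} if it is a rational linear combination of Chern classes of coherent analytic sheaves. When $X$ is projective these are the algebraic classes, and the Lefschetz standard conjecture (LSC) asks that the inverses of the Hard Lefschetz isomorphisms be induced by such classes on $X\times X$. The LSC is a special case of the Hodge conjecture for $X\times X$, and the Hodge conjecture has two classical strengthenings.

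\begin{KHC}[cf.\ \cite{Vo}]
Every rational Hodge class on $X$ is analytic.
\end{KHC}

\begin{GHC}[\cite{Gr}]
Suppose $X$ is projective, and let $W\subset H^k(X,\Q)$ be a Hodge substructure with $W^{p,q}=0$ for $p<c$. Then $W$ vanishes on the complement of a closed algebraic subset of codimension at least $c$.
\end{GHC}

The first statement does not hold for all $X$: Voisin \cite{Vo} disproved it for certain four-dimensional tori of Weil type. Our first result is that it holds throughout the generalized Kummer deformation classes.

\begin{Th}[Theorem \ref{KHCproof}]\label{main1}
Let $Y$ be an irreducible holomorphic symplectic manifold (IHSM) of generalized Kummer deformation type of dimension $2n\geq4$, not necessarily projective. Then every rational Hodge class on every power of $Y$ is analytic.
\end{Th}

\begin{Cor}\label{LSC}
For every such $Y$ and every $k\leq 2n$, some analytic class on $Y\times Y$ induces an isomorphism $H^{4n-k}(Y,\Q)\to H^k(Y,\Q)$. If $L$ is the class of a line bundle with nonzero Beauville--Bogomolov--Fujiki square, this isomorphism can be taken to be the inverse of $L^{2n-k}$.
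\end{Cor}

Our second result strengthens what is known in the projective case.

\begin{Th}[Theorem \ref{GHCproof}]\label{main2}
Let $Y$ be a projective IHSM of generalized Kummer deformation type of dimension $2n\geq 4$. Then the general Hodge conjecture holds for every power of $Y$, in every degree and every coniveau.
\end{Th}

We prove both theorems for products of such manifolds, of any dimensions, whose intermediate Jacobians are isogenous. We do not treat other products, and we do not know whether vector bundles suffice in Theorem \ref{main1}.

For projective $Y$, Foster \cite{Fo1} proved the LSC in degrees $<2(n+1)(j-1)/j$, where $j$ is the least prime factor of $n+1$. He later obtained all degrees for even $n$ \cite{Fo2}. His criterion and the Fourier--Mukai kernels of Donovan, Wang and Zhang \cite{DWZ} give the LSC for all $n$; see \cite[Proposition 4.3]{WW}. The usual Hodge conjecture for projective $Y$ is due to Floccari and Varesco \cite{FV} for $n=2$ and to Floccari \cite{Fl1} for $n=3$. It has now been proved for all powers of a projective $Y$, by Floccari and Fu \cite{FF1} for even $n$ and by Wen and Wen \cite{WW} for odd $n$; see also \cite{FF2}. These last papers are the closest to ours. They show that $Y$ is motivated by its intermediate Jacobian $J$, and then use the Hodge conjecture for the powers of the abelian fourfold $J$ \cite{Ma2,Fl2}. Their statement on Hodge classes is the case $k=2c$ of Theorem \ref{main2}. It is also the case of Theorem \ref{main1} in which $Y$ lies on the projective locus, a countable union of hypersurfaces in the five-dimensional moduli space. Outside the projective setting, the closest result we know is Markman's theorem that rational Hodge isometries between IHSMs of $K3^{[n]}$-type are analytic \cite{Ma3}.

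The reduction to $J$ is also our starting point. Without a polarization, however, Hodge structures are not semisimple, and $Y$ may carry no Lefschetz operator that preserves Hodge types. We replace semisimplicity by equivariance for the group $\Spin(H^2(Y,\Q))$, and we replace the inverse Lefschetz operator by a hyperholomorphic Fourier--Mukai kernel. In this way $H^*(Y,\Q)$ becomes an equivariant analytic quotient of the cohomology of powers of $J$. The treatment of the classes not invariant under translations follows the plan of \cite{FF1,WW} and uses their topological results.

It remains to understand the complex torus $J$. When its Hodge group is reductive, we show that it is, up to isogeny over $\C$, a product of orthogonal and general linear groups, as in Zarhin's theorem for projective $K3$ surfaces \cite{Za}. When it is not reductive, we show that all Hodge classes come from an abelian surface which is a quotient of $J$. This step rests on a sharp bound for the tensor power of the spin representation in which a given representation first occurs (Lemma \ref{domination}). The same bound yields Theorem \ref{main2}, by the method of domination that goes back to Grothendieck \cite{Gr} and was developed by Abdulali \cite{Ab}. Together with \cite{WW}, known cases of the general Hodge conjecture for abelian varieties, such as those in \cite{Ab,OA}, apply to particular periods. We do not use them.

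Section \ref{Background} collects the geometric input in the K\"ahler setting. Section \ref{Jacobian} treats the powers of $J$, and section \ref{Main} contains the proofs of the results above.

\section{Conventions}
\begin{enumerate}
\item \textbf{IHSMs.} The letter $Y$ denotes an IHSM of generalized Kummer deformation type of dimension $2n\geq4$. It is projective only when we say so.

\item \textbf{Coefficients.} We write $H^*(X)$ for $H^*(X,\Q)$. A complex class is called analytic if it is a $\C$-linear combination of analytic classes. For a rational class the two meanings agree.

\item \textbf{Hodge structures.} The circle $U(1)$ acts on $H^{p,q}$ by $z^{p-q}$, and Tate twists are omitted. Hodge classes are the rational classes fixed by $U(1)$.

\item \textbf{Correspondences.} A linear map $H^*(X)\to H^*(X')$ is analytic if it is induced by an analytic class on $X\times X'$. The \emph{K\"unneth factors} in $H^*(X')$ of a class on $X\times X'$ are the elements of the image of the induced map.
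\end{enumerate}

\section{Background and preliminary results}\label{Background}

\subsection{IHSMs of generalized Kummer type}
For an abelian surface $A$, let $Kum_n(A)$ be the fiber over $0$ of the summation map $A^{[n+1]}\to A$. By definition $Y$ is a K\"ahler deformation of $Kum_n(A)$. Put $V=H^2(Y)$. The Beauville--Bogomolov--Fujiki form $q$ on $V$ has signature $(3,4)$, and we use it to identify $\so(V)$ with $\wedge^2V$. The automorphisms of $Y$ acting trivially on $V$ deform with $Y$ \cite{HT}. Those acting trivially on $H^3(Y)$ as well form a group $\Gamma$, which on $Kum_n(A)$ is the group $A[n+1]$ of translations.

\begin{Th}[{\cite{LL,Ve1}; see \cite[Section 2]{GKLR}}]\label{LLV}
Every $L\in V$ with $q(L)\neq0$ satisfies the Hard Lefschetz theorem. The corresponding $\mathfrak{sl}_2$-triples generate a semisimple graded Lie algebra
$$\llv(Y)=\llv_{-2}\oplus\llv_0\oplus\llv_2\subset \mathrm{End}\,H^*(Y).$$
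Here $\llv_2$ consists of the cup products with classes in $V$, and $\llv_0$ is the sum of $\so(V)$ and the line spanned by the grading operator. The action of $\so(V)$ integrates to an action of $\Spin(V)$ by graded ring automorphisms, which is the standard one on $V$. The action of $U(1)$ factors through a homomorphism $h:U(1)\to\Spin(V_\R)$.
\end{Th}

These actions depend only on the cohomology ring. They are therefore compatible with parallel transport, and they commute with $\Gamma$.

The space $H^3(Y)$ has dimension $8$ and Hodge types $(2,1)$ and $(1,2)$, and it is the spin representation \cite{OG,Ma2}. Let $J$ be the associated intermediate Jacobian, a complex torus of dimension $4$, and put
$$S=H^1(J)=H^3(Y)^*.$$
Then $\Spin(V)$ acts on the cohomology of $J^a\times Y^b$, and $h$ induces the Hodge structure. The representation $S$ has an invariant nondegenerate symmetric form $\beta$, unique up to scale, and
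\begin{equation}\label{clifford}
S\otimes S\cong\bigoplus_{j=0}^3\wedge^jV,\qquad \wedge^jV\cong\wedge^{7-j}V.
\end{equation}

\begin{Lem}\label{invariance}
A class on $J^a\times Y^b$ that remains a Hodge class under all small deformations of $Y$ is $\Spin(V)$-invariant.
\end{Lem}
\begin{proof}
Let $\sigma$ be the symplectic form of $Y$. The Lie algebra of $h(U(1))$ is spanned by $\mathrm{Re}\,\sigma\wedge\mathrm{Im}\,\sigma$. By the local Torelli theorem, the planes $\langle\mathrm{Re}\,\sigma,\mathrm{Im}\,\sigma\rangle$ of the small deformations fill an open subset of the Grassmannian of $V_\R$. Their bivectors span $\wedge^2V_\R$, and all of them annihilate the class.
\end{proof}

\subsection{Analytic classes and $K$-theory}
After extension of scalars to the sheaf of real analytic functions, which is flat over $\mathcal O_X$, a coherent sheaf $\cF$ on $X$ has a finite locally free resolution $P$. This defines its class in topological $K$-theory, and hence its Chern classes \cite{AH}. We record the following standard facts.

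\begin{Lem}\label{calculus}
The analytic classes on a compact K\"ahler manifold form a graded subring containing the Hodge classes of degree $2$. They are preserved by pullback and pushforward along holomorphic maps. Consequently, compositions and tensor products of analytic maps are analytic, and analytic maps preserve analytic classes.
\end{Lem}
\begin{proof}
Let $C(X)$ be the $\Q$-span of the total Chern characters of coherent sheaves. Derived tensor products and derived pullbacks show that $C(X)$ is a ring and is compatible with pullback. Let $\mathcal{T}or_i^{\pm}$ be the eigensheaves of $\mathcal{T}or_i(\cF,\cF)$ for the exchange of the two factors. The topological class of $\sum_i(-1)^i([\mathcal{T}or_i^+]-[\mathcal{T}or_i^-])$ is
$$[(P\otimes P)^+]-[(P\otimes P)^-]=\psi^2[P],$$
where $\psi^2$ is the Adams operation. Thus $C(X)$ is stable under the operator acting by $2^k$ on $H^{2k}(X)$, so it is graded and contains all Chern classes. Conversely, for $k>0$ the class $ch_k(\cF)$ is proportional to the linear coefficient of the polynomial $m\mapsto c_k(\cF^{\oplus m})$. Hence $C(X)$ is the space of analytic classes.

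The Todd class is a unit in $C(X)$, so compatibility with pushforward follows from the Riemann--Roch theorem for proper holomorphic maps \cite{Le}. The assertion on degree $2$ is the Lefschetz $(1,1)$ theorem.
\end{proof}

For a twisted coherent sheaf $\cF$ of rank $\rho>0$, Markman's class $\kappa(\cF)$ is the $\rho$-th root, with constant term $\rho$, of the Chern character of the untwisted derived tensor product $\cF^{\otimes\rho}\otimes\det(\cF)^{-1}$. It is analytic by Lemma \ref{calculus}. For an untwisted sheaf it equals $ch(\cF)\exp(-c_1(\cF)/\rho)$.

\subsection{A universal deformation of a moduli space of sheaves}
Let $\cM$ be a smooth projective moduli space of stable sheaves on an abelian surface $A$, with primitive Mukai vector $v$ of square $2n+2$. Let $\mathcal E$ be a twisted universal sheaf. The sheaf
$$E=\mathcal{E}xt^1_{\pi_{13}}(\pi_{12}^*\mathcal E,\pi_{23}^*\mathcal E)$$
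on $\cM\times\cM$ has rank $2n+2$. The relative $\mathcal{E}xt^0$ vanishes, and the relative $\mathcal{E}xt^2$ is supported on the diagonal. Write $\hat A=\mathrm{Pic}^0(A)$.

\begin{Th}[{\cite[Section 12 and Theorem 13.3]{Ma2}; see also \cite{Fo1}}]\label{Markman}
For every $n\geq2$ one can choose $\cM$, with $v$ of positive rank, so that the following holds. Over a connected component $\mathfrak M^0$ of the moduli space of marked IHSMs of generalized Kummer type of dimension $2n$ there are a universal family $Y_t$, a family of tori $\cT_t$ isogenous to the family of intermediate Jacobians, and a family of quotients $\cM_t=(\cT_t\times Y_t)/\Gamma$, such that:
\begin{enumerate}
\item At some point $t_0$ we have $\cM_{t_0}=\cM$ and $\cT_{t_0}=A\times\hat A$, the manifold $Y_{t_0}$ is an Albanese fiber of $\cM$, and the quotient map is given by the action of $A\times\hat A$ on $\cM$.
\item For every $t$, the sheaf $E$ deforms flatly to a twisted reflexive sheaf $E_t$ on $\cM_t\times\cM_t$.
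\end{enumerate}
\end{Th}

Local systems on $\mathfrak M^0$ are trivial \cite[Lemma 2.1]{Ma4}, so the classes $\kappa(E_t)$ form a flat section. Every $Y$ of dimension $2n$ occurs among the $Y_t$. The next statement adapts the use of these classes in \cite{Ma2,Fo1}.

\begin{Prop}\label{kappa}
There is a $\Spin(V)$-invariant analytic class $\kappa_Y\in H^*(J\times Y)$ such that:
\begin{enumerate}
\item the restriction of $\kappa_Y$ to $J\times\{y\}$ has a nonzero component in $H^4(J)$;
\item every graded $\Q$-subalgebra of $H^*(Y)$ containing the K\"unneth factors of $\kappa_Y$ and the class of a point contains $H^*(Y)^\Gamma$.
\end{enumerate}
\end{Prop}
\begin{proof}
Write $Y=Y_t$, fix $y_0\in Y$, and pull back $\kappa(E_t)$ along
$$\cT_t\times Y\to\cM_t\times\cM_t,\qquad(a,y)\mapsto([a,y_0],[0,y]).$$
Transfer the result to $J\times Y$ by the isogeny. The class $\kappa_Y$ so obtained is analytic for every $t$ and flat in $t$. It is invariant by Lemma \ref{invariance}. Properties (1) and (2) are topological, so we check them on $\cT_{t_0}\times Y_{t_0}$.

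Let $\rho>0$ be the rank of $v$. Let $e$ be a rational Chern character of $\mathcal E$; it is well defined up to the exponential of a class in $H^2(\cM)$. Write $e|_{A\times Y}=\sum\gamma_j\otimes a_j$, where the $\gamma_j$ form a homogeneous basis of $H^*(A)$. Let $\cF$ be the family on $A\times\cT_{t_0}$ of translates and twists of the sheaf $y_0$, and define
$$u:H^*(A)\to H^*(\cT_{t_0}),\qquad u(\gamma)=\int_Ach(\cF)^\vee\gamma.$$
The diagonal of $\cM\times\cM$ has codimension $2n+4=\dim(\cT_{t_0}\times Y)$. Hence Riemann--Roch gives, modulo the class of a point,
\begin{equation}\label{kappaformula}
\kappa_Y=-\sum_j\exp(\lambda')u(\gamma_j)\otimes\exp(\lambda)a_j
\end{equation}
for some $\lambda'\in H^2(\cT_{t_0})$ and $\lambda\in H^2(Y)$. We have used that $H^1(Y)=0$.

The restriction of $u(\gamma)$ to $\hat A$ is the Fourier transform $\int_Ach(\mathcal P)^\vee v^\vee\gamma$, where $\mathcal P$ is the Poincar\'e bundle. Since $\rho>0$, the class $v^\vee$ is a unit, and so $u$ is injective. Moreover $v^\vee v=\rho^2-(2n+2)[pt]$. The restriction of $\kappa_Y$ to $\hat A\times\{y\}$ is therefore $2n+2-\rho^2[pt]$, which proves (1).

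Let $R$ be a subalgebra as in (2). By (\ref{kappaformula}) and the injectivity of $u$, it contains all $\exp(\lambda)a_j$. For an even class $\gamma\in v^\perp$, the class $\int_A\gamma^\vee e|_{A\times Y}$ has no term of degree $0$, and the terms of degree $2$ of these classes fill $H^2(Y)$ \cite[Theorem 0.2]{Yo}. As $R$ is graded, it contains $H^2(Y)$, and hence all homogeneous components of the $a_j$. The K\"unneth factors of the components of $e$ generate $H^*(\cM)$ \cite[Corollary 2 and Section 3]{Ma1}. So $R$ contains the image of $H^*(\cM)\to H^*(Y)$, which is $H^*(Y)^\Gamma$.
\end{proof}

\subsection{The isotypic components of the cohomology}
For a character $\chi$ of $\Gamma$, let $H_\chi\subset H^*(Y,\C)$ be the corresponding eigenspace.

\begin{Th}[Floccari--Fu, Wen--Wen]\label{FFWW}
Let $Y=Kum_n(A)$, and let $i:Z\hookrightarrow Y$ be the component of largest dimension of the fixed locus of the involution $-1$.
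\begin{enumerate}
\item \cite[Theorem 2.6 and Corollary 6.4]{FF1} Each $H_\chi$ is generated, as a module over $H^*(Y,\C)^\Gamma$, by one nonzero homogeneous class $\eta_\chi$.
\item \cite[Theorem 2.2]{FF1} If $n$ is even, the $\Gamma$-translates of $[Z]$ span the regular representation of $\Gamma$.
\item \cite[Section 1.1 and Corollary 4.2]{WW} If $n$ is odd, $Z$ is an IHSM preserved by the $2$-torsion subgroup $\Gamma[2]$. Let $D\subset H^2(Z)$ be the kernel of averaging over $\Gamma[2]$, and let $\omega$ be an ample class on $Y$. The span of the $\Gamma$-translates of $\omega\cup[Z]$ and of $i_*D$ contains the regular representation of $\Gamma$.
\end{enumerate}
\end{Th}

\begin{Cor}\label{characters}
For every $Y$, statement (1) holds, and each $H_\chi$ contains a nonzero homogeneous analytic class that is $\Spin(V)$-invariant.
\end{Cor}
\begin{proof}
The group $\Gamma$ and the involution deform with $Y$. Hence so do statement (1), the submanifold $Z$, and the subspace $D$. The fixed locus of a symplectic involution is symplectic. For odd $n$, the line $H^{2,0}(Z)$ is therefore spanned by $\sigma|_Z$, which is fixed by $\Gamma[2]$. Thus $D$ has type $(1,1)$ on every deformation.

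Consider the span of the translates of $[Z]$ and, for odd $n$, of $i_*D$. By Lemma \ref{calculus} it consists of analytic classes on every deformation, so its elements are invariant by Lemma \ref{invariance}. It is graded, and every character occurs in it by (2) and (3), since $\Gamma$ fixes $\omega$.
\end{proof}

\subsection{A hyperholomorphic Fourier--Mukai kernel}
The following is the input behind the LSC for projective $Y$ in \cite{Fo2} and \cite[Proposition 4.3]{WW}. We recall how it is assembled, to make clear that $Y$ need not be projective.

\begin{Th}[Donovan--Wang--Zhang, Markman]\label{FM}
For every $Y$ there are an IHSM $Y'$ of the same deformation type and an isomorphism $\phi:H^*(Y')\to H^*(Y)$ with the following properties: $\phi$ and $\phi^{-1}$ are analytic, $\phi(H^k(Y'))=H^{4n-k}(Y)$ for all $k$, and $\phi\,\llv(Y')\,\phi^{-1}=\llv(Y)$.
\end{Th}
\begin{proof}
Let $\cU$ be a locally free kernel of an equivalence $D^b(X')\to D^b(X)$ between deformation equivalent projective IHSMs. The class $\kappa(\cU)\sqrt{td_{X'\times X}}$ induces an isomorphism $\phi$, whose inverse is induced by $\kappa(\cU^\vee)\sqrt{td_{X'\times X}}$. It conjugates the two Lie algebras by \cite[Theorem A]{Ta}. By \cite[Section 4]{Ma3} it reverses degrees and determines a Hodge isometry $\psi:H^2(X')\to H^2(X)$, through which it intertwines the actions of the two spin groups. In every dimension $2n$, \cite[Sections 4--5]{DWZ} provides such a kernel between generalized Kummer varieties, which is slope-stable for a K\"ahler class of the form $(\omega,\psi(\omega))$.

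One now deforms $\cU$ as in \cite[Section 5]{Ma3}. The class $\kappa(\cU)$ is invariant under the diagonal spin group. By Verbitsky's theorem \cite{Ve2}, $\cU$ therefore extends as a stable twisted vector bundle over the twistor line of $(\omega,\psi(\omega))$. Stability is open in $\omega$, so we may assume that the very general fiber over this line has trivial Picard group. Continue the twistor line of $\psi(\omega)$ to a chain of twistor lines that ends at $Y$ and has only manifolds with trivial Picard group at its nodes. Such a chain exists for every $Y$ \cite{Ve1}. At a node the K\"ahler cones of the two factors are their positive cones, $\psi$ identifies them, and stability is independent of the K\"ahler class. So the bundle extends along the whole chain. Its $\kappa$-class is flat, and at the end of the chain we obtain $Y'$ and $\phi$.
\end{proof}

\section{Analytic classes on powers of the intermediate Jacobian}\label{Jacobian}

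In this section we prove the following.

\begin{Th}\label{torus}
For every $Y$, every Hodge class on every power of $J$ is analytic.
\end{Th}

\subsection{Invariant tensors}
We regard $S^{\otimes k}$ as a K\"unneth summand of $H^k(J^k)$, so that we may speak of analytic tensors.

\begin{Lem}\label{tensors}
Analytic tensors are preserved by tensor products, by permutations of the factors, and by contraction with $\beta$. Every $\Spin(V)$-invariant tensor is analytic.
\end{Lem}
\begin{proof}
The first two operations come from external products and, up to sign, from automorphisms of $J^k$. The dual form $\beta^*\in S\otimes S$ is a Hodge class of degree $2$ on $J\times J$, so it is analytic. As $\beta^*$ is nondegenerate, $(\beta^*)^8\neq0$. The functional $s\mapsto\int_{J\times J}s\cup(\beta^*)^7$ on $S\otimes S$ is thus nonzero and invariant, so it is a nonzero multiple of $\beta$. Hence contraction preserves analytic tensors.

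The space $(\wedge^4S)^{\Spin(V)}$ is a line, spanned by the Cayley form. It is analytic in $H^4(J)$ by Proposition \ref{kappa}(1). The K\"unneth projectors of $J$ are analytic, being polynomials in the pullback by multiplication by $2$. Pulling back by the sum $J^4\to J$ and projecting to $S^{\otimes4}$, we see that the Cayley form is an analytic tensor. By Schwarz's first fundamental theorem for $\Spin_7$ \cite{Sch}, every invariant tensor is a combination of permuted tensor products of $\beta^*$ and the Cayley form.
\end{proof}

Every equivariant map $S^{\otimes a}\to S^{\otimes b}$ is a contraction with an invariant tensor, so it preserves analytic tensors. We may therefore call a vector in any representation of $\Spin(V)$ \emph{analytic} if it is a sum of images of analytic tensors under equivariant maps. This notion is preserved by tensor products and by equivariant maps, over $\Q$ or over $\C$.

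\subsection{Elementary subgroups of the spin group}

\begin{Def}
An element of $\so(V_\C)$ is \emph{elementary} if it acts on $V_\C$ as a diagonalizable operator of rank two with nonzero eigenvalues $1$ and $-1$. A connected reductive $\Q$-subgroup $G\subset\Spin(V)$ is \emph{elementary} if its complex Lie algebra $\g_\C$ is generated by elementary elements.
\end{Def}

The next lemma is a version of Zarhin's theorem \cite{Za} that needs no polarization.

\begin{Lem}\label{structure}
Let $G$ be elementary. There are an orthogonal decomposition $V_\C=V_0\oplus V_1\oplus\dots\oplus V_m$ and a decomposition $\g_\C=\g_1\oplus\dots\oplus\g_m$ such that for each $j\geq1$ either
\begin{enumerate}
\item $\g_j=\so(V_j)$, or
\item $V_j=L_j\oplus L_j^*$ with both summands isotropic, and $\g_j=\mathfrak{gl}(L_j)$.
\end{enumerate}
Every elementary element of $\g_\C$ lies in some $\g_j$, and the elementary elements of $\g_j$ are conjugate up to sign under $G(\C)$.
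\end{Lem}
\begin{proof}
The representation $V_\C$ is semisimple. Let $V_0$ be its space of invariants, and split $V_0^\perp$ orthogonally into minimal nondegenerate subrepresentations $V_j$. Each $V_j$ is either irreducible, or of the form $L_j\oplus L_j^*$ with both summands irreducible and isotropic. A skew operator has even rank, so an elementary element of $\g_\C$ acts nontrivially on exactly one $V_j$. Hence $\g_\C=\bigoplus\g_j$, where $\g_j\subset\so(V_j)$ is reductive and contains an elementary element $x$.

Put $L=V_j$ and $\mathfrak l=\so(L)$ in the first case, and $L=L_j$ and $\mathfrak l=\mathfrak{gl}(L)$ in the second. Use upper indices for eigenspaces of $x$, so that $\mathfrak l=\mathfrak l^{-1}\oplus\mathfrak l^0\oplus\mathfrak l^1$. After changing the sign of $x$ if necessary, $L^1$ is a line $\C e$. The map $y\mapsto ye$ is an isomorphism $\mathfrak l^{-1}\to L^0$.

The line $\C e$ is stable under $\g_j^0\oplus\g_j^1$. Since $L$ is irreducible, the Poincar\'e--Birkhoff--Witt theorem gives $\g_j^{-1}e=L^0$. Thus $\g_j^{-1}=\mathfrak l^{-1}$. Reductivity gives $\dim\g_j^1=\dim\g_j^{-1}$, so also $\g_j^1=\mathfrak l^1$. As $x$ and $\mathfrak l^{\pm1}$ generate $\mathfrak l$, we conclude that $\g_j=\mathfrak l$. The conjugacy statement follows from Witt's theorem in the first case, and from the conjugacy of rank one projectors in the second.
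\end{proof}

\begin{Lem}\label{domination}
Let $G$ be elementary, let $M$ be an irreducible representation of $G_\C$, and let $r\geq0$ be an integer. Suppose that all eigenvalues on $M$ of all elementary elements of $\g_\C$ lie in $\{-\frac r2,-\frac r2+1,\dots,\frac r2\}$. Then $M$ occurs in $S_\C^{\otimes r}$.
\end{Lem}
\begin{proof}
By Lemma \ref{structure}, $\g_\C$ has a Cartan subalgebra with a basis $x_1,\dots,x_s$ of elementary elements acting on mutually orthogonal planes. Write weights in the dual coordinates. The Weyl group acts by signed permutations, so it preserves the Euclidean norm.

The $x_i$ extend to a standard basis of a Cartan subalgebra of $\so(V_\C)$. The weights of $S_\C$ are therefore exactly the vectors $(\pm\frac12,\dots,\pm\frac12)$. They all have the same norm, so each is an extremal weight of an irreducible summand of $S_\C$.

By hypothesis each coordinate of the highest weight of $M$ is a sum of $r$ terms $\pm\frac12$. So this weight is a sum of $r$ weights of $S_\C$. The Parthasarathy--Ranga Rao--Varadarajan theorem \cite{Ku} states that if $\mu_1,\mu_2$ are extremal weights of irreducible representations $M_1,M_2$, then the irreducible representation with extremal weight $\mu_1+\mu_2$ occurs in $M_1\otimes M_2$. Applying it repeatedly proves the lemma.
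\end{proof}

\begin{Lem}\label{reductive}
Let $G$ be an elementary group whose real points contain $h(U(1))$. Then every $G$-invariant tensor in $S^{\otimes k}$ is analytic.
\end{Lem}
\begin{proof}
The $G$-invariants in $S\otimes S$ are Hodge classes of degree $2$, so they are analytic. By (\ref{clifford}), all $G$-invariants in $\wedge^*V_\C$ are analytic. In the notation of Lemma \ref{structure}, these include the vectors of $V_0$, the volume elements $\omega_j\in\wedge^{\dim V_j}V_j$, and, in case (2), the identity $z_j\in\mathfrak{gl}(L_j)\subset\wedge^2V_\C$.

Contract $\omega_j\otimes\omega_j$ with $q$ in $\dim V_j-1$ pairs of indices. The result is a nonzero multiple of the projector $p_j\in V_\C\otimes V_\C$ onto $V_j$, so $p_j$ is analytic. In case (2), so is the projector $(p_j+z_j)/2$ onto $L_j$. By the first fundamental theorems for $SO$ and $GL$, permuted tensor products of the elements just listed span the $G$-invariants in the tensor algebra of $V_\C$. All these invariants are therefore analytic.

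For even $k$, (\ref{clifford}) shows that $S^{\otimes k}$ is a summand of a sum of tensor powers of $V$. For odd $k$ there are no invariants, since $h(-1)$ acts on $S$ by $-1$.
\end{proof}

\subsection{The Hodge group and the proof of Theorem \ref{torus}}
From now on $G$ denotes the Hodge group, that is, the smallest $\Q$-subgroup of $\Spin(V)$ whose real points contain $h(U(1))$. It is connected. In a rational representation of $G$, a rational vector is fixed by $G$ exactly when it is fixed by $U(1)$, and likewise for stable subspaces.

Let $x_0\in\g_\C$ be the element acting on $H^{p,q}$ by $(p-q)/2$. It is elementary. The group $G_\C$ is generated by the $\mathrm{Aut}(\C)$-conjugates of the image of $h_\C$. Hence $\g_\C$ is generated by the $\mathrm{Aut}(\C)$-conjugates of $x_0$, and these are elementary too.

Let $\NS=V^G$ be the rational N\'eron--Severi group, and put $T=\NS^\perp$. The form $q$ has signature $(1,4)$ on the real $(1,1)$-classes, so $\NS\cap T$ has dimension at most one.

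\begin{Lem}\label{dichotomy}
If $\NS\cap T=0$, then $G$ is elementary. If $\NS\cap T=\Q\ell\neq0$, then
$$\ell\wedge T\subset\g\subset\wedge^2T.$$
\end{Lem}
\begin{proof}
We first show that $T/(\NS\cap T)$ is irreducible. Let $T'\subset T$ be a Hodge substructure. If $\sigma\notin T'_\C$, then $T'\subset\NS$. If $\sigma\in T'_\C$, then $T'^\perp\subset\NS$, and so $T'=T$.

In the first case $V=\NS\oplus T$ is thus semisimple. Since $G$ acts on it with finite kernel, $G$ is reductive, and hence elementary.

In the second case $\g\subset\wedge^2T$, because $\g$ annihilates $\NS$. The kernel of the action of $\wedge^2T$ on $T/\Q\ell$ is $\ell\wedge T$. This kernel is isomorphic to $T/\Q\ell$ as a representation of $G$, so its intersection with $\g$ is either zero or all of it. If the intersection were zero, $G$ would act with finite kernel on an irreducible representation and would be reductive. Then $q$ would be nondegenerate on $V^G=\NS$, a contradiction.
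\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
Each K\"unneth summand of $H^*(J^m)$ is the image of some $S^{\otimes k}$ under pullback by a diagonal map. This surjection has a $\Spin(V)$-equivariant section, so Hodge classes lift along it. It suffices to show that every $\alpha\in(S^{\otimes k})^G$ is analytic. If $\NS\cap T=0$, this follows from Lemmas \ref{dichotomy} and \ref{reductive}.

Suppose that $\NS\cap T=\Q\ell\neq0$. Write $\NS=\Q\ell\oplus N_0$. Then $N_0$ is negative definite. The space $V'=N_0^\perp$ is nondegenerate, and it contains both $\ell$ and a positive definite subspace of dimension three, so $\dim V'\geq4$. Choose an isotropic $\ell'\in V'$ with $q(\ell,\ell')=1$. Let $x\in\so(V')$ be the rational elementary element with $x\ell=\ell$ and $x\ell'=-\ell'$. We have $T=V'\cap\ell^\perp$, so $\mathfrak u=\ell\wedge T$ is the $1$-eigenspace of $x$ in $\so(V')$. It is the nilradical of the parabolic subalgebra stabilizing the line $\Q\ell$.

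\smallskip
\textbf{Step 1: An abelian surface.} Let $S_0\subset S$ be the $\frac12$-eigenspace of $x$, a rational subspace of dimension $4$. The stabilizer of $\ell$ in $\Spin(V)$ contains $G$ and preserves $S_0$. It acts on $S_0$ through the spin representation of $\Spin(\ell^\perp/\Q\ell)$. So $S_0$ is a Hodge substructure, and $S_0=H^1(B)$ for a two-dimensional quotient torus $J\to B$. As a representation of this stabilizer,
$$H^2(B)=\wedge^2S_0=\Q\theta\oplus(\ell^\perp/\Q\ell)$$
for an invariant class $\theta$.

The intersection form of $B$ is invariant. The two summands are therefore orthogonal, and on the second the form is a multiple of $q$. The multiple is positive, since both forms are positive on the real plane of type $(2,0)+(0,2)$. Now $H^2(B)$ has signature $(3,3)$, while $\ell^\perp/\Q\ell$ has signature $(2,3)$. So the Hodge class $\theta$ has positive square, and $B$ is an abelian surface.

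The Hodge classes on powers of an abelian surface are polynomials in divisor classes \cite{MZ}. Pulling back to powers of $J$, we find that every $G$-invariant tensor in $S_{0,\C}^{\otimes r}$ is analytic.

\smallskip
\textbf{Step 2: Reduction to $B$.} The group $G'=\Spin(V')$ is elementary, and it contains $G$ by Lemma \ref{dichotomy}. By Lemmas \ref{reductive} and \ref{tensors}, $G'$-equivariant maps between tensor powers of $S_\C$ preserve analytic tensors.

Decompose $S_\C^{\otimes k}$ into irreducible representations of $G'_\C$. The components of $\alpha$ are $G$-invariant, so we may assume that $\alpha$ is a complex $G$-invariant vector in one irreducible summand $M$. By Lemma \ref{dichotomy}, $\mathfrak u$ annihilates $\alpha$. Hence $\alpha$ lies in the eigenspace of $x$ in $M$ with the largest eigenvalue, say $r/2$.

All elementary elements of $\so(V'_\C)$, including $-x$, are conjugate to $x$. Lemma \ref{domination} therefore gives a $G'$-equivariant embedding $\iota:M\to S_\C^{\otimes r}$. The eigenspace of $x$ in $S_\C^{\otimes r}$ with eigenvalue $r/2$ is exactly $S_{0,\C}^{\otimes r}$. So $\iota(\alpha)$ is analytic by Step 1. A $G'$-equivariant left inverse of $\iota$ sends it back to $\alpha$, and so $\alpha$ is analytic.
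\end{proof}

\section{The main results}\label{Main}

\subsection{Correspondences from the intermediate Jacobian}

\begin{Def}
Let $\cR(Y)\subset H^*(Y)$ be the sum of the images of all $\Spin(V)$-equivariant analytic maps $H^*(J^k)\to H^*(Y)$, for $k\geq0$.
\end{Def}

\begin{Lem}\label{R}
The subspace $\cR(Y)$ is a graded subalgebra containing $H^*(Y)^\Gamma$. A $\Spin(V)$-invariant class in $H^*(Y,\C)$ lies in $\cR(Y)_\C$ if and only if it is analytic.
\end{Lem}
\begin{proof}
The homogeneous components of an invariant analytic class on $J^k\times Y$ are invariant and analytic, so $\cR(Y)$ is graded. If $f$ and $g$ are equivariant analytic maps, then so is $\Delta_Y^*\circ(f\otimes g)$. Thus $\cR(Y)$ is closed under products.

Taking $k=0$ shows that invariant analytic classes, such as $1$ and the class of a point, lie in $\cR(Y)$. Conversely, $\Spin(V)$ is semisimple, so an invariant class in $\cR(Y)$ is a sum of images of invariant classes on powers of $J$. These are analytic by Theorem \ref{torus}. Finally, $H^*(Y)^\Gamma\subset\cR(Y)$ by Proposition \ref{kappa}(2).
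\end{proof}

\begin{Prop}\label{surjective}
For every $Y$ we have $\cR(Y)=H^*(Y)$.
\end{Prop}
\begin{proof}
By Lemma \ref{R} and Corollary \ref{characters}, it suffices to show that $\eta_\chi\in\cR(Y)_\C$ for every $\chi$. The piece of lowest degree of $H_\chi$ is the line $\C\eta_\chi$. By Poincar\'e duality between $H_\chi$ and $H_{\chi^{-1}}$, the piece of highest degree is also a line, say $\C\tau_\chi$. The semisimple group $\Spin(V)$ preserves both lines, so it fixes $\eta_\chi$ and $\tau_\chi$.

\smallskip
\textbf{Step 1: The class $\tau_\chi$ is analytic.} Let $z\in H_\chi$ be the class given by Corollary \ref{characters}. It lies in $\cR(Y)_\C$. Since $\eta_{\chi^{-1}}$ generates $H_{\chi^{-1}}$, there is a homogeneous $a\in H^*(Y,\C)^\Gamma$ with $\int_Yza\eta_{\chi^{-1}}\neq0$. Then $za$ is a nonzero multiple of $\tau_\chi$. So $\tau_\chi$ lies in $\cR(Y)_\C$, and it is analytic by Lemma \ref{R}.

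\smallskip
\textbf{Step 2: The class $\eta_\chi$ is analytic.} Decompose $H_\chi$ into irreducible representations of $\llv(Y)_\C$. They are graded, so one of them, $M$, contains $\tau_\chi$. The degrees of $M$ and of $H_\chi$ are symmetric about $2n$, so $M$ also contains $\eta_\chi$.

Take $Y'$ and $\phi$ as in Theorem \ref{FM}. Then $M'=\phi^{-1}(M)$ is an irreducible representation of $\llv(Y')_\C$. Its pieces of lowest and highest degree are the lines spanned by $\phi^{-1}(\tau_\chi)$ and $\phi^{-1}(\eta_\chi)$ respectively. Both classes are therefore invariant under the spin group of $Y'$. The first is analytic by Step 1, so it lies in $\cR(Y')_\C$.

An irreducible representation of $\llv(Y')_\C$ is generated by its piece of lowest degree under $\llv_2$, that is, under cup product with $H^2(Y')$. As $H^2(Y')\subset\cR(Y')$, we get $M'\subset\cR(Y')_\C$. By Lemma \ref{R}, $\phi^{-1}(\eta_\chi)$ is analytic. Applying $\phi$, we see that the invariant class $\eta_\chi$ is analytic, and so it lies in $\cR(Y)_\C$.
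\end{proof}

\subsection{Proofs of the main results}
Let $Y_1=Y,Y_2,\dots,Y_m$ be IHSMs of generalized Kummer type, of any dimensions at least $4$, whose intermediate Jacobians are isogenous to $J$. Let $b\geq0$, and put
$$X=Y_1\times\dots\times Y_m\times J^b.$$

\begin{Th}[Theorem \ref{main1}]\label{KHCproof}
Every Hodge class on $X$ is analytic.
\end{Th}
\begin{proof}
By Proposition \ref{surjective}, each $H^*(Y_i)$ is the target of an equivariant analytic surjection from a finite sum of cohomology rings of powers of its intermediate Jacobian. The spin group of $Y_i$ is semisimple, so this surjection has a rational equivariant section. The section commutes with $U(1)$ by Theorem \ref{LLV}. Taking tensor products and using the isogenies, we obtain rational maps
\begin{equation}\label{retract}
H^*(X)\xrightarrow{\ s\ }\bigoplus_\nu H^*(J^{k_\nu})\xrightarrow{\ \pi\ }H^*(X),\qquad\pi\circ s=\mathrm{id},
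\end{equation}
where $s$ commutes with $U(1)$ and $\pi$ is analytic. If $\alpha$ is a Hodge class, then $s(\alpha)$ is analytic by Theorem \ref{torus}. Hence $\alpha=\pi(s(\alpha))$ is analytic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{LSC}]
Every representation of $\Spin(V)$ is self-dual, because $\dim V$ is odd. Poincar\'e duality thus gives an equivariant rational isomorphism $H^{4n-k}(Y)\cong H^k(Y)$. It commutes with $U(1)$, so it is induced by a Hodge class on $Y\times Y$. The same is true of the inverse of $L^{2n-k}$. Now apply Theorem \ref{KHCproof}.
\end{proof}

The following consequence is due to Varesco \cite{Va} in the projective case.

\begin{Cor}
Let $Y_1$ and $Y_2$ be IHSMs of generalized Kummer type, of any dimensions at least $4$. Every isomorphism of rational Hodge structures $H^2(Y_1)\to H^2(Y_2)$ that preserves $q$ up to a scalar is analytic.
\end{Cor}
\begin{proof}
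Such a map identifies the two orthogonal Lie algebras and their elements $x_0$. The two spin representations are isomorphic over $\C$, and hence over $\Q$. So the intermediate Jacobians are isogenous, and Theorem \ref{KHCproof} applies to $Y_1\times Y_2$.
\end{proof}

\begin{Th}[Theorem \ref{main2}]\label{GHCproof}
If $Y_1,\dots,Y_m$ are projective, then the general Hodge conjecture holds for $X$.
\end{Th}
\begin{proof}
The torus $J$ is now an abelian variety. The Hodge index theorem gives $\NS\cap T=0$, so $G$ is elementary by Lemma \ref{dichotomy}. Let $W\subset H^k(X)$ be a Hodge substructure with $W^{p,q}=0$ for $p<c$. It is polarizable, so we may assume that it is irreducible. Put $r=k-2c\geq0$. The embedding $s$ in (\ref{retract}) makes $W$ a rational representation of $G$.

The eigenvalues of $x_0$ on $W_\C$ lie in $\{-\frac r2,-\frac r2+1,\dots,\frac r2\}$. As $W$ is defined over $\Q$, the same holds for all $\mathrm{Aut}(\C)$-conjugates of $x_0$. These conjugates generate $\g_\C$, so each factor $\g_j$ in Lemma \ref{structure} contains one of them. By the last assertion of that lemma, the same bound holds for every elementary element of $\g_\C$.

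Lemma \ref{domination} now shows that every irreducible summand of $W_\C$ occurs in $S_\C^{\otimes r}$. Since $S$ is self-dual, there is a nonzero rational $G$-invariant class
$$\zeta\in S^{\otimes r}\otimes W\subset H^{2r+2c}(J^r\times X).$$
It is a Hodge class, so it is algebraic by Theorem \ref{KHCproof}.

Choose a smooth complete intersection curve $C\subset J$, so that $S\to H^1(C)$ is injective. The restriction of $\zeta$ to $C^r\times X$ is nonzero. Its K\"unneth factors in $H^*(X)$ form a nonzero Hodge substructure of $W$, hence all of $W$. This restriction is represented by a cycle of codimension $r+c$, that is, of dimension $\dim X-c$. The image $Z\subset X$ of the support of this cycle has codimension at least $c$. The class vanishes on $C^r\times(X\setminus Z)$, and therefore $W$ vanishes on $X\setminus Z$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ab} Abdulali, S.: \textit{Hodge structures on abelian varieties of type III}. Ann. of Math. 155 (2002), 915--928.

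\bibitem{AH} Atiyah, M. F., Hirzebruch, F.: \textit{The Riemann--Roch theorem for analytic embeddings}. Topology 1 (1962), 151--166.

\bibitem{DWZ} Donovan, W., Wang, C., Zhang, N.: \textit{D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type}. Preprint, arXiv:2611.04118.

\bibitem{Fl1} Floccari, S.: \textit{The Hodge and Tate conjectures for hyper-K\"ahler sixfolds of generalized Kummer type}. Preprint, arXiv:2308.02267.

\bibitem{Fl2} Floccari, S.: \textit{K3 surfaces associated with varieties of generalized Kummer type}. Geom. Topol. 30 (2026), 1129--1154.

\bibitem{FF1} Floccari, S., Fu, L.: \textit{On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type of dimension divisible by four}. Preprint, arXiv:2610.31740.

\bibitem{FF2} Floccari, S., Fu, L.: \textit{On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type of dimension not divisible by 4}. Preprint, arXiv:2612.14964.

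\bibitem{FV} Floccari, S., Varesco, M.: \textit{Algebraic cycles on hyper-K\"ahler varieties of generalized Kummer type}. arXiv:2308.04865.

\bibitem{Fo1} Foster, J.: \textit{The Lefschetz standard conjectures for IHSMs of generalized Kummer deformation type in certain degrees}. Eur. J. Math. 10 (2024), article 34.

\bibitem{Fo2} Foster, J.: \textit{The Lefschetz standard conjectures for $4d$-dimensional Kummer-type hyper-K\"ahler varieties}. Preprint, arXiv:2512.04114.

\bibitem{GKLR} Green, M., Kim, Y., Laza, R., Robles, C.: \textit{The LLV decomposition of hyper-K\"ahler cohomology}. Math. Ann. 382 (2022), 1517--1590.

\bibitem{Gr} Grothendieck, A.: \textit{Hodge's general conjecture is false for trivial reasons}. Topology 8 (1969), 299--303.

\bibitem{HT} Hassett, B., Tschinkel, Y.: \textit{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}. Mosc. Math. J. 13 (2013), 33--56.

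\bibitem{Ku} Kumar, S.: \textit{Proof of the Parthasarathy--Ranga Rao--Varadarajan conjecture}. Invent. Math. 93 (1988), 117--130.

\bibitem{Le} Levy, R. N.: \textit{The Riemann--Roch theorem for complex spaces}. Acta Math. 158 (1987), 149--188.

\bibitem{LL} Looijenga, E., Lunts, V.: \textit{A Lie algebra attached to a projective variety}. Invent. Math. 129 (1997), 361--412.

\bibitem{Ma1} Markman, E.: \textit{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}. J. Reine Angew. Math. 544 (2002), 61--82.

\bibitem{Ma2} Markman, E.: \textit{The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians}. J. Eur. Math. Soc. 25 (2023), 231--321.

\bibitem{Ma3} Markman, E.: \textit{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic}. Compos. Math. 160 (2024); arXiv:2204.00516.

\bibitem{Ma4} Markman, E.: \textit{On the existence of universal families of marked irreducible holomorphic symplectic manifolds}. Kyoto J. Math. 61 (2021), 207--223.

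\bibitem{MZ} Moonen, B., Zarhin, Yu.: \textit{Hodge classes on abelian varieties of low dimension}. Math. Ann. 315 (1999), 711--733.

\bibitem{OG} O'Grady, K.: \textit{Compact tori associated to hyperk\"ahler manifolds of Kummer type}. Int. Math. Res. Not. (2021), no. 16.

\bibitem{OA} OpenAI: \textit{The rational Hodge conjecture for CM abelian varieties}. Preprint (2026), github.com/openai/math.

\bibitem{Sch} Schwarz, G. W.: \textit{Invariant theory of $G_2$ and $\mathrm{Spin}_7$}. Comment. Math. Helv. 63 (1988), 624--663.

\bibitem{Ta} Taelman, L.: \textit{Derived equivalences of hyperk\"ahler varieties}. Geom. Topol. 27 (2023), 2649--2693.

\bibitem{Va} Varesco, M.: \textit{Hodge similarities, algebraic classes, and Kuga--Satake varieties}. arXiv:2304.02519.

\bibitem{Ve1} Verbitsky, M.: \textit{Cohomology of compact hyper-K\"ahler manifolds and its applications}. Geom. Funct. Anal. 6 (1996), 601--611.

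\bibitem{Ve2} Verbitsky, M.: \textit{Hyperholomorphic bundles over a hyper-K\"ahler manifold}. J. Algebraic Geom. 5 (1996), 633--669.

\bibitem{Vo} Voisin, C.: \textit{A counterexample to the Hodge conjecture extended to K\"ahler varieties}. Int. Math. Res. Not. (2002), no. 20, 1057--1075.

\bibitem{WW} Wen, X., Wen, Y.: \textit{On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type: the remaining cases}. Preprint, arXiv:2612.01140.

\bibitem{Yo} Yoshioka, K.: \textit{Moduli spaces of stable sheaves on abelian surfaces}. Math. Ann. 321 (2001), 817--884.

\bibitem{Za} Zarhin, Yu.: \textit{Hodge groups of K3 surfaces}. J. Reine Angew. Math. 341 (1983), 193--220.
\end{thebibliography}
\end{document}
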